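\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{propo}{Proposition}[section]
\newtheorem{lemma}[propo]{Lemma}
\newtheorem{corol}[propo]{Corollary}
\newtheorem{theo}[propo]{Theorem}
\newtheorem*{maintheo}{Main Theorem}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\supp}{supp}
\def\F{\mathbb{F}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\PGL{\mathrm{PGL}}
\def\PSL{\mathrm{PSL}}
\def\bG{\mathbf{G}}
\def\bT{\mathbf{T}}
\def\bX{\mathbf{X}}
\def\tL{\tilde L}
\def\eps{\varepsilon}

\begin{document}

\title[The Guralnick--Thompson theorem for linear groups]
{Eigenspaces in cross-characteristic representations and the Guralnick--Thompson theorem for linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite irreducible subgroup of $\GL_n(\F)$, where $\F$ is an algebraically closed field of any characteristic. Suppose that $G$ is generated by matrices whose product is scalar and whose largest eigenspaces have codimensions adding up to at most $2n+e$. We prove that every composition factor of $G$ is cyclic, alternating, of Lie type in the characteristic of $\F$, or of order bounded in terms of $e$ alone. This extends the Guralnick--Thompson conjecture from permutation groups to linear groups, and it applies to all linearly rigid tuples over finite fields. The proof rests on new bounds for the eigenspaces of elements of any order in cross-characteristic representations of almost simple groups of Lie type.
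\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be a vector space of dimension $n>1$ over an algebraically closed field $\F$ of characteristic $\ell\geq 0$. For $x\in\GL(V)$, denote by $\nu(x)$ the codimension of a largest eigenspace of $x$. We are interested in the finite irreducible groups $G=\langle x_1,\dots,x_r\rangle\leq\GL(V)$ such that, for a given $e\geq0$,
\begin{equation}\label{cond}
x_1\cdots x_r\ \text{ is scalar}\qquad\text{and}\qquad \nu(x_1)+\dots+\nu(x_r)\leq 2n+e .
\end{equation}

Such generators arise in at least three ways. First, any generators $y_i$ of an irreducible group satisfy $\sum\nu(y_i)\geq n$. If this sum is at most $n+e$, as it is for $n$ pseudo-reflections, then adjoining the inverse of their product gives \eqref{cond}.

Secondly, a tuple with product $1$ is called \emph{linearly rigid} if it is determined among such tuples, up to simultaneous conjugation in $\GL(V)$, by the Jordan forms of its members \cite{Ka,SV}. Every irreducible linearly rigid tuple satisfies \eqref{cond} with $e=0$.

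Thirdly, consider the branch cycles of a covering of the Riemann sphere by a surface of genus $\gamma$. By the Riemann--Hurwitz formula and Scott's inequality \cite{Sc}, they satisfy \eqref{cond} with $e=2\gamma$ on every irreducible constituent of the complex permutation module.

Our aim is to decide which simple groups can be composition factors of such a group. This belongs to the general problem of recognising a linear group from the Jordan forms of its generators. In that direction Di Martino, Pellegrini and Zalesski \cite{DPZ} showed that, in cross characteristic, almost cyclic elements of prime-power order are confined to the Weil representations, the groups $\PSL_2(q)$ and finitely many other groups; see \cite{Za} for the alternating groups. Their main tool is the inequality $\sum\nu(y_i)\geq n$, combined with the generation theorems of Guralnick and Saxl \cite{GS}.

Katz's algorithm \cite{Ka,DR} constructs rigid tuples, but it does not identify the groups they generate. These have been determined for special shapes, such as hypergeometric triples in characteristic zero \cite{BH} and Thompson tuples over finite fields \cite{Vo}. For coverings of bounded genus, Guralnick and Thompson \cite{GT} conjectured that only finitely many composition factors occur besides the cyclic and alternating ones. The proof of their conjecture was completed by Frohardt and Magaard \cite{FM}; see \cite{NZ} for its history and for refinements.

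We prove the following linear version, for all fields at once.

\begin{maintheo}
For every $e\geq0$ there is a number $N(e)$, independent of $n$, $r$ and $\F$, with the following property. Let $G\leq\GL(V)$ be a finite irreducible group generated by elements satisfying \eqref{cond}. Then every composition factor of $G$ is cyclic, alternating, of Lie type in characteristic $\ell$, or of order at most $N(e)$.
\end{maintheo}

\begin{corol}\label{rigid}
Apart from finitely many exceptions, which do not depend on $\F$, every non-abelian composition factor of a finite irreducible group generated by a linearly rigid tuple over $\F$ is alternating or of Lie type in characteristic $\ell$.
\end{corol}

Neither infinite family can be omitted from the Main Theorem. An $m$-cycle, an $(m-1)$-cycle and a transposition with product $1$ satisfy \eqref{cond} on the deleted permutation module, and the classical groups in characteristic $\ell$ provide many examples \cite{DR,Vo}. For primitive groups we may replace $2n+e$ by $(2+c)n$, with an absolute constant $c>0$ (Theorem \ref{prim}).

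The heart of the matter is the class of groups studied in \cite{DPZ}. Let $L$ be a finite simple group of Lie type in characteristic $p\neq\ell$, and let $L\leq G\leq\Aut L$. By a \emph{cross-characteristic representation} of $G$ we mean a projective representation on $V$ whose restriction to $L$ has no composition factor of dimension $1$.

\begin{theo}\label{lie}
There is an absolute constant $c>0$ such that, if $|L|$ is large enough and $x_1,\dots,x_r$ generate $G$ and have product $1$, then $\sum\nu(x_i)\geq(2+c)n$ in every cross-characteristic representation of $G$.
\end{theo}

This depends on the following bounds for single elements. If $L$ is classical with natural module of dimension $m>8$, and $x\in\Aut L$ is induced by a linear map $\hat x$ of that module, let $\supp(x)$ be the least rank of $\hat x-\lambda$ for $\lambda$ in the ground field. For all other $x$ put $\supp(x)=m$.

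\begin{theo}\label{eigen}
Let $V$ be a cross-characteristic representation of $G$, let $x\in G$ and let $\delta>0$.
\begin{itemize}
\item[(1)] If $|L|$ is large enough in terms of $\delta$ and the rank of $L$, then every eigenspace of $x$ has dimension at most $(1/|x|+\delta)n$.
\item[(2)] For $k\geq2$ there is $S=S(k,\delta)$ such that, if $L$ is classical and $\supp(x^j)\geq S$ for $0<j<k$, then every eigenspace of $x$ has dimension at most $(1/k+\delta)n$.
\end{itemize}
\end{theo}

Some eigenspace always has dimension at least $n/|x|$, so (1) is asymptotically exact. The order of $x$ may be divisible by $\ell$, and then the theorem bounds the number of Jordan blocks. For $\ell=0$, estimates of this kind follow from the character bounds of \cite{Gl,LST,LT}. For $\ell>0$, certain Brauer character values of linear groups are bounded in \cite{BLST}, and minimal polynomials are studied in \cite{TZ}. The general bound $\nu(x)\geq n/\alpha(x)$, where $\alpha(x)$ conjugates of $x$ generate $\langle L,x\rangle$, never gives more than $n/2$, and is too weak for Theorem \ref{lie}.

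Our main tool is Lemma \ref{vdm}, a form of the Vandermonde argument familiar from Galois descent. It requires only that a few conjugates of one operator under the powers of $x$ commute. It therefore applies even to elements, such as Singer cycles, which lie in no proper parabolic subgroup. The use of abelian unipotent subgroups goes back to Landazuri and Seitz \cite{LaS}. The comparison with spherical and Euclidean groups in Lemma \ref{sign} follows an idea of \cite{GT,FM}; compare the almost Galois coverings of \cite{NZ}.

We treat separately: (i) the classical groups of large rank (Section \ref{large}); (ii) the groups of bounded rank (Section \ref{bounded}); (iii) generators of almost simple groups, groups of symplectic type and tensor-induced groups (Section \ref{systems}); (iv) arbitrary irreducible groups (Section \ref{final}). The classification of finite simple groups is assumed. The Frohardt--Magaard theorem is used only for imprimitive groups. We do not compute the constants, and we do not determine which modules for the alternating groups, or for the groups in characteristic $\ell$, actually occur.

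\begin{notation}
We put $\kappa(x)=\kappa_V(x)=1-\nu(x)/n$. This is the relative dimension of a largest eigenspace, and it makes sense for $x\in\PGL(V)$. The Brauer character of $V$ is $\varphi$, and $V^H$ is the fixed space of $H$. If $\ell=0$, all finite groups count as $\ell'$-groups.

If $L\leq\PGL(V)$ is as above, then $\tL\leq\GL(V)$ denotes the quasi-simple group which covers it. For large $L$ the centre of $\tL$ is a $p'$-group. Hence the $p$-subgroups of $L$ lift uniquely to $\tL$, and we identify them with their lifts.

We often argue with a sequence of groups, fields and modules, and we suppress the index. The symbols $o(\cdot)$ and $O(\cdot)$ and the word `bounded' refer to this sequence. We pass to subsequences freely. An estimate proved for all sequences of elements is uniform in the element.
\end{notation}

\section{Preliminaries}

\subsection{Bounds for eigenspaces}

The following facts are elementary; the last is Clifford's theorem for a cyclic quotient.

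\begin{lemma}\label{elem}
Let $x,y\in\GL(V)$.
\begin{itemize}
\item[(1)] $\nu(xy)\leq\nu(x)+\nu(y)$ and $\kappa(x)\leq\kappa(x^j)$.
\item[(2)] Passing to the graded space of an $x$-stable filtration does not decrease the dimension of any eigenspace. In particular $\kappa(x\otimes z)\leq\kappa(x)$ for every invertible matrix $z$.
\item[(3)] If $V=\bigoplus_{0\leq i<a}x^iV_0$ and $x^aV_0=V_0$, then $\ker(x-\lambda)\cong V_0\cap\ker(x^a-\lambda^a)$.
\item[(4)] Let $\pi_{\lambda,j}$ be the number of Jordan blocks of $x$ with eigenvalue $\lambda$ and size at least $j\geq1$. Then $\sum\pi_{\lambda,j}=n$ and $\sum\pi_{\lambda,j}^2=\dim C_{\End V}(x)$. Hence $\kappa(x)^2n^2\leq\dim C_{\End V}(x)\leq\kappa(x)n^2$.
\item[(5)] If $x$ normalises $Q$ and $\langle Q,x\rangle$ is finite and irreducible, then $V$ has a decomposition as in {\rm(3)} in which $V_0$ is an irreducible $Q$-module and $\langle x^a\rangle$ is the stabiliser in $\langle x\rangle$ of its isomorphism class.
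\end{itemize}
\end{lemma}

\begin{lemma}\label{vdm}
Let $x\in\GL(V)$, $u\in\End V$ and $u_j=x^jux^{-j}$. Suppose that $u_0,\dots,u_{k-1}$ commute and that $\dim\ker(u-u_j)\leq\delta n$ for $0<j<k$. Then $\kappa(x)\leq 1/k+k^2\delta$. If moreover $u$ commutes with $x^k$, then
$$\kappa(x)\leq\kappa(x^k)/k+k^2\delta.$$
\end{lemma}

\begin{proof}
The kernel of $\Delta=\prod_{i<j<k}(u_j-u_i)$ has dimension at most $k^2\delta n$. Let $E=\ker(x-\lambda)$, and let $E_0$ be a complement to $E\cap\ker\Delta$ in $E$. Suppose that $\sum_{i<k}u^iv_i=0$ with $v_i\in E_0$. Applying $x^j$ gives $\sum_i u_j^{\,i}v_i=0$ for $0\leq j<k$. As the $u_j$ commute, Cramer's rule gives $\Delta v_i=0$, so all $v_i$ vanish. Thus $(v_i)\mapsto\sum u^iv_i$ embeds $E_0^k$ in $V$. If $u$ commutes with $x^k$, the image lies in $\ker(x^k-\lambda^k)$.
\end{proof}

The next lemma, in the spirit of the Hall--Higman theorem, allows non-abelian subgroups.

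\begin{lemma}\label{coprime}
Let $Q\leq\GL(V)$ be a finite $\ell'$-group, normalised by an element $x$ of finite order. For $g\in\langle x\rangle$ put
$\tau(g)=\frac1{n|Q|}\sum_{y\in Q}\varphi(y^{-1}y^g)$. Then $\tau(g)\geq0$, and the following holds.
\begin{itemize}
\item[(1)] If $x$ is an $\ell'$-element, then $|\varphi(x)|\leq\tau(x)^{1/2}n$.
\item[(2)] If $x^k$ centralises $Q$ and $k>1$, then $\kappa(x)\leq\kappa(x^k)/k+\max_{0<j<k}\tau(x^j)^{1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Define $\tau_\theta$ in the same way for an irreducible character $\theta$ of $Q$. By Schur's orthogonality relations, $\tau_\theta(g)=0$ if $\theta^g\neq\theta$. Otherwise $\theta(1)^2\tau_\theta(g)=|\hat\theta(g)|^2$ for an ordinary extension $\hat\theta$ of $\theta$, and this is the trace of $g$ on the simple ideal $e_\theta\mathbb{C}Q$. The function $\tau$ is the average of the $\tau_\theta$ over the constituents of $V$, weighted by dimension. So (1) follows from Lemma \ref{elem}(5) and the Cauchy--Schwarz inequality.

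For (2), note that $V'=\ker(x^k-\lambda^k)$ is a $\langle Q,x\rangle$-module containing $\ker(x-\lambda)$. Write a composition factor of $V'$ as $S=\bigoplus_{i<a}x^iS_0$, where $S_0$ affords $\theta$ and $k=ab$. Put $z=x^a$. The $\langle z\rangle$-module $\End S_0\cong e_\theta\F Q$ is a summand of a permutation module. Its fixed space therefore has the same dimension as in characteristic zero, namely $\theta(1)^2b^{-1}\sum_{0\leq j<b}\tau_\theta(z^j)$.

As $z^b$ is scalar on $S_0$, at most $b$ of the numbers in Lemma \ref{elem}(4) for $z$ are non-zero. List them as $\pi_1,\dots,\pi_b$, adding zeros if necessary. Then
$$\sum_{i=1}^b\Big(\frac{\pi_i}{\theta(1)}-\frac1b\Big)^2=\frac1b\sum_{0<j<b}\tau_\theta(z^j).$$
Hence $\kappa_S(x)=\kappa_{S_0}(z)/a\leq 1/k+\big(\frac1k\sum_{0<j<k}\tau_\theta(x^j)\big)^{1/2}$. Multiply by $\dim S$, sum over $S$, and apply Cauchy--Schwarz again.
\end{proof}

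\subsection{Generating systems}

A \emph{system} of genus $\gamma$ for a finite group $G$ is a generating tuple $(a_1,b_1,\dots,a_\gamma,b_\gamma,x_1,\dots,x_r)$ with $\prod[a_j,b_j]\prod x_i=1$. Given a projective representation $V$ of $G$, put
$$\eps(V)=2\gamma-2+\sum_i\big(1-\kappa_V(x_i)\big).$$
Thus \eqref{cond} gives a system of genus $0$ for the image of $G$ in $\PGL(V)$, with $\eps(V)\leq e/n$.

A subgroup $H$ of index $t$ defines a branched covering of surfaces, and so inherits a system. Its elements $x_c$ are indexed by the cycles $c$ of the $x_i$ on $G/H$, and $x_c$ is the conjugate of $x_i^{|c|}$ determined by a coset in $c$. By the Riemann--Hurwitz formula, every projective representation $W$ of $H$ satisfies
\begin{equation}\label{RH}
\eps(W)=t(2\gamma-2)+\sum_i\Big(t-\sum_{c\text{ a cycle of }x_i}\kappa_W(x_c)\Big).
\end{equation}

A \emph{length} on a group is a class function $s$ with values in $[0,1]$ such that $s(1)=0$, $s(x^{-1})=s(x)$ and $s(xy)\leq s(x)+s(y)$. In a sequence of groups with lengths, a sequence of elements $x$ has \emph{type} $k\in\{1,2,\dots,\infty\}$ if $s(x^j)$ converges for every $j$, and $k$ is the least $j\geq 1$ for which the limit is $0$. Every sequence has a subsequence which has a type.

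\begin{lemma}\label{sign}
Consider a sequence of finite groups $G$, with systems and projective representations $V$ such that $\limsup\eps(V)\leq0$. Let $K\trianglelefteq G$ and let $s$ be a length on $G/K$. Suppose that, along every subsequence, elements $x\in G$ of type $k$ satisfy
\begin{equation}\label{local}
\limsup\kappa(x)\leq1/k,\quad\text{with strict inequality if $k<\infty$ and $x^k\notin K$.}
\end{equation}
Then, along a subsequence, either $G/K$ is soluble, or $G/K$ has a normal subgroup of bounded index generated by boundedly many elements of length $o(1)$.
\end{lemma}

\begin{proof}
Applying \eqref{local} to an element of $G\setminus K$ on which $\kappa$ is largest, we see that $\kappa$ is eventually bounded away from $1$ on $G\setminus K$. Hence boundedly many $x_i$ lie outside $K$. If $\gamma\geq1$, then eventually $\gamma=1$ and all $x_i$ lie in $K$, so $G/K$ is abelian.

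Let $\gamma=0$. We may assume that the $x_i$ outside $K$ are, in order, $x_1,\dots,x_h$, where $h$ is constant and $x_i$ has type $k_i$. By \eqref{local}, $\sum(1-1/k_i)\leq2$. Let $\Gamma=\langle y_1,\dots,y_h\mid y_1\cdots y_h=1\rangle$, which maps onto $G/K$. Let $\Pi$ be the quotient of $\Gamma$ by the relations $y_i^{k_i}=1$ for $k_i<\infty$.

If $\sum(1-1/k_i)=2$, then $\Pi$ is a Euclidean, infinite dihedral or infinite cyclic group, so it is soluble. Moreover \eqref{local} forces $x_i^{k_i}\in K$ eventually, whenever $k_i<\infty$. So $G/K$ is a quotient of $\Pi$.

If the sum is less than $2$, then $\Pi$ is finite. The kernel of $\Gamma\to\Pi$ is then generated by finitely many fixed products of conjugates of the $y_i^{\pm k_i}$. Its image in $G/K$ is the required subgroup.
\end{proof}

\section{The classical groups of large rank}\label{large}

In this section $V$ is a cross-characteristic representation of $G$, and $L$ is classical. Its natural module $W$ has large dimension $m$ over $\F_q$; thus $q$ is a square in the unitary case.

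If $L$ is not linear, its automorphisms are induced by semilinear similarities of $W$, and a \emph{$d$-space} is a totally singular subspace of dimension $d$. If $L$ is linear, we give $W\oplus W^*$ the quadratic form $(w,f)\mapsto f(w)$. The automorphisms of $L$ are then induced by semilinear similarities which preserve or interchange the summands. In this case a \emph{$d$-space} is a totally singular subspace $U'\oplus U''$, where $U'\leq W$ and $U''\leq W^*$ both have dimension $d$. For $d\leq m/5$, the group $L$ is transitive on $d$-spaces.

For $u,v$ in a $d$-space $U$, let $\rho(u,v)$ be the map which sends $w\in W$ to
$$w+(w,u)v-(w,v)u,\qquad w+(w,u)u,\qquad w+u''(w)u'$$
in the unitary or orthogonal, the symplectic, and the linear case, respectively. These maps generate an elementary abelian $p$-subgroup $R_U$ of $L$. It is isomorphic to the additive group of skew-Hermitian, alternating, symmetric or arbitrary $d\times d$ matrices, and $\rho:U\times U\to R_U$ is polynomial of degree at most $2$ over $\F_p$.

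An automorphism $g$ carries $R_U$ to $R_{gU}$, and a linear isometry fixing $U$ pointwise centralises $R_U$. If $U\perp U_1$, then $R_U$ and $R_{U_1}$ commute. Suppose further that $U\cap U_1=0$ and $5\leq d\leq m/10$. Then a subgroup $\SL_d(q)$ of the stabiliser of $U\oplus U_1$ acts naturally on $U$ (on $U'$ in the linear case) and centralises $R_{U_1}$. It fixes no non-trivial character of $R_U$, so its orbits on these characters have length at least $d$.

\begin{lemma}\label{fix}
Put $\eta(d)=(3/4)^{\lfloor d/2\rfloor}$. There is an absolute constant $C$ such that $\dim V^{R_U}\leq C\eta(d)n$ for every $d$-space $U$ with $d\leq m/10$.
\end{lemma}

\begin{proof}
Write $\dim V^{R_U}=\beta(d)n$. Let $U_1$ be a $d_1$-space with $d\leq d_1\leq m/5$, and let $\chi:R_{U_1}\to\F_p$ be a non-zero homomorphism. Then $\chi\circ\rho$ is a non-zero polynomial function of degree at most $2$, so it is non-zero at a proportion at least $1/4$ of the points. A uniformly random $d$-space $U\leq U_1$ can be obtained by choosing $d$ independent random vectors, and then a random $d$-space containing them. Hence $\chi$ vanishes on $R_U$ with probability at most $\eta(d)$. Decomposing $V$ into weight spaces for $R_{U_1}$, we get
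\begin{equation}\label{beta}
0\leq\beta(d)-\beta(d_1)\leq\eta(d).
\end{equation}

Let $D=\lfloor m/10\rfloor$. Given two $D$-spaces $U_1$ and $U_2$, there is a $D$-space $U_3$ which is orthogonal to both and meets each trivially. Apply \eqref{beta} inside $U_1\oplus U_3$ and inside $U_2\oplus U_3$. It follows that $V^{R_{U_1}}\cap V^{R_{U_2}}$ has codimension at most $2\eta(D)n$ in $V^{R_{U_1}}$.

The order of $R_{U_1}$ is at least a fixed positive power of $|L|$, while $L$ has $|L|^{O(1/m)}$ conjugacy classes \cite{LiP}. So $R_{U_1}$ meets a class $\mathcal C$ whose size is at least a fixed positive power of $|L|$. By \cite[Theorem 1.1]{LiS}, every element of $L$ is a product of $O(\log|L|/\log|\mathcal C|)$ members of $\mathcal C$. As $L$ is $2$-generated, $\tL$ is generated by an absolutely bounded number $C_1$ of conjugates of $R_{U_1}$. Since $V^{\tL}=0$, we obtain $\beta(D)\leq2C_1\eta(D)$. Now use \eqref{beta} with $d_1=D$.
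\end{proof}

\begin{lemma}\label{space}
Given $k\geq2$ and $d$, there is a number $S$ with the following property. Let $E$ be a subspace of codimension $s$ in $W$; in the linear case, let $E$ be a sum of such subspaces of $W$ and $W^*$. If $x\in\Aut L$ and $\supp(x^j)\geq2s+S$ for $0<j<k$, then $E$ contains a $d$-space $U$ such that
$$U\perp x^jU\quad\text{and}\quad U\cap x^jU=0\qquad(0<j<k).$$
\end{lemma}

\begin{proof}
We build $U$ one vector at a time; in the linear case the vectors are taken alternately from $W$ and $W^*$. Let $U_0$ be the space constructed so far, and put $Y=\sum_{|j|<k}x^jU_0$, so that $\dim Y\leq4kd$. We need a singular vector $v\in E\cap Y^\perp$ such that, for $0<j<k$, the vectors $v$ and $x^jv$ are orthogonal and linearly independent modulo $Y$.

Singularity and orthogonality amount to at most $k\log_pq$ equations of degree at most $2$ over $\F_p$, and $v=0$ is a solution. Warning's second theorem \cite[Theorem 6.11]{LN} states that a soluble system in $a$ variables over $\F_p$, whose degrees add up to $b$, has at least $p^{a-b}$ solutions. So we have at least $q^{m-s-4kd-2k}$ candidates for $v$.

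Independence fails only if $v\in Y$, or $x^jv-\lambda v\in Y$ for some $j$ and some $\lambda\in\F_q$. The kernel of the additive map $x^j-\lambda$ on $W$ (or $W^*$) has at most $q^{m-\supp(x^j)/2}$ elements. Indeed, this is clear if $x^j$ is linear or interchanges $W$ and $W^*$, and otherwise the kernel has at most $q^{m/2}$ elements. Hence at most $q^{4kd}+kq^{1+4kd+m-s-S/2}$ vectors are excluded. As $m-s\geq S$, a suitable $v$ exists when $S$ is large.
\end{proof}

The following proposition contains Theorem \ref{eigen}(2).

\begin{propo}\label{class}
Let $k\geq2$ and $\delta>0$. There is $S=S(k,\delta)$ such that the following holds for $x\in G$.
\begin{itemize}
\item[(1)] If $\supp(x^j)\geq S$ for $0<j<k$, then $\kappa(x)\leq1/k+\delta$.
\item[(2)] If $\supp(x^j)\geq2\supp(x^k)+S$ for $0<j<k$, then $\kappa(x)\leq\kappa(x^k)/k+\delta$.
\end{itemize}
\end{propo}

\begin{proof}
Choose $d\geq5$ with $k^2(C\eta(d)+1/d)\leq\delta$, and take $S$ large; note that $m\geq S$. In case (1) let $E$ be the whole space. In case (2) we have $\supp(x^k)<m/2$, so $x^k$ is induced by a linear isometry whose fixed space on $W$ has codimension $\supp(x^k)$. Let $E$ be its fixed space. Take $U\leq E$ as in Lemma \ref{space}. In case (2), $x^k$ centralises $R_U$.

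Choose $u\in\F R_U$ on which the characters of $R_U$ take distinct values. The operators $u_j=x^jux^{-j}$ with $0\leq j<k$ commute. Fix $0<j<k$, and let $V_{\chi,\psi}$ denote the weight spaces of $R_U\times R_{x^jU}$. Then $\ker(u-u_j)=\bigoplus_\psi V_{\chi(\psi),\psi}$ for a bijection $\psi\mapsto\chi(\psi)$. The summand with $\chi(\psi)=1$ has dimension at most $C\eta(d)n$, by Lemma \ref{fix}. Every other summand has at most $1/d$ of the dimension of the $\psi$-weight space of $R_{x^jU}$, because of the action of $\SL_d(q)$ described above. Now apply Lemma \ref{vdm}.
\end{proof}

\begin{corol}\label{gap}
There is an absolute constant $c_0>0$ such that, for large $m$, every $1\neq x\in G$ satisfies $\kappa(x)\leq1-c_0$.
\end{corol}

\begin{proof}
Let $S\geq S(2,1/4)$ be a fixed integer. If $\supp(x)\geq S$, then $\kappa(x)\leq3/4$. Otherwise $x$ is induced by an isometry supported on a non-degenerate subspace (a direct summand, in the linear case) of dimension at most $2S$. Take $S$ conjugates of $x$ supported on the members of an orthogonal, respectively direct, sum. Their product $y$ has $\supp(y)\geq S$. Hence $S\nu(x)\geq\nu(y)\geq n/4$.
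\end{proof}

\section{The groups of bounded rank}\label{bounded}

In this section we prove Theorem \ref{eigen}(1). Consider a sequence of groups $L=O^{p'}(\bG^\sigma)$, where $\bG$ is an adjoint simple algebraic group of bounded rank and $\sigma$ is a Steinberg endomorphism. Let $q$ be the absolute value of the eigenvalues of $\sigma$ on the character group of a $\sigma$-stable maximal torus, and assume that $q\to\infty$. Then $\tL$ is a quotient of $\bG_{\rm sc}^\sigma$, and the dimensions of its non-trivial irreducible modules tend to infinity \cite{LaS}.

Throughout, $\tL$ has no trivial composition factor on $V$, the element $x\in\GL(V)$ has finite order and normalises $\tL$, and $\bar x$ is the automorphism of $L$ it induces. We have to show that
\begin{equation}\label{goal}
\kappa(x)\leq1/|\bar x|+o(1).
\end{equation}
By Lemma \ref{elem}(2), (3) and (5), we may and do assume that $\tL$ is irreducible. Then $\bar x$ determines $x$ up to a scalar.

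\subsection{Automorphisms}

By \cite[Theorem 2.5.4]{GLS}, $\bar x$ is induced by an automorphism $\xi$ of the abstract group $\bG$ which commutes with $\sigma$, and $\xi$ is unique modulo $\langle\sigma\rangle$. It is the product of an algebraic automorphism and a power $\iota^a$. Here $\iota$ is the standard $p$-power Frobenius map, or its square root when $\bG$ has a special isogeny onto itself. We call $a$ the degree of $\xi$. If $a>0$, then $\xi$ is a Steinberg endomorphism.

\begin{lemma}\label{dich}
The automorphism $\bar x$ normalises a proper $\sigma$-stable parabolic subgroup or a $\sigma$-stable maximal torus of $\bG$.
\end{lemma}

\begin{proof}
The abelian group $\langle\xi,\sigma\rangle$ is generated by an element $y$ of degree $0$ and an element $\sigma_0$ of positive degree. Let $\mathbf S$ be a $\sigma_0$-stable maximal torus of $C_\bG(y)^\circ$, and let $\mathbf M$ be the derived group of $C_\bG(\mathbf S)$. These groups are stable under $\xi$ and $\sigma$. If $\mathbf M=1$, then $C_\bG(\mathbf S)$ is a maximal torus.

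Otherwise $C_{\mathbf M}(y)^\circ\neq1$, because a connected group having an algebraic automorphism with finitely many fixed points is soluble \cite[10.12]{St}. By the maximality of $\mathbf S$, the group $C_{\mathbf M}(y)^\circ$ is unipotent. So $\bar x$ normalises a non-trivial $p$-subgroup of $L$, and the Borel--Tits theorem \cite[Theorem 3.1.3]{GLS} applies.
\end{proof}

\begin{lemma}\label{index}
Let $\bX$ be a $\sigma$-stable maximal torus, or the unipotent radical of a proper $\sigma$-stable parabolic subgroup, and put $X=\bX^\sigma$. If $\bar x$ normalises $\bX$ and $\bar x\notin Z(X)$, then $|X:C_X(\bar x)|\to\infty$.
\end{lemma}

\begin{proof}
Let $d=\dim\bX$, so that $|X|\geq(q-1)^d$. Choose $\xi$ with $0\leq\deg\xi<\deg\sigma$. If $\deg\xi>0$, then some power of $\bar x$ is induced by a Steinberg endomorphism of degree at most $\frac12\deg\sigma$. Hence $|C_X(\bar x)|\leq(\sqrt q+1)^d$.

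If $\deg\xi=0$, then $\xi$ does not centralise $\bX$. This is standard for tori; for unipotent radicals it follows from $C_{\Aut L}(X)=Z(X)$, see \cite[2.6.5 and 3.1.4]{GLS}. So $C_\bX(\xi)$ is a proper closed subgroup of $\bX$. It is defined by equations of bounded degree, so it has boundedly many components. Hence $|C_X(\bar x)|=O(q^{d-1})$.
\end{proof}

\subsection{Unipotent elements and parabolic subgroups}

\begin{lemma}\label{unip}
If $1\neq u\in\tL$ is a $p$-element, then $\varphi(u)=o(n)$.
\end{lemma}

\begin{proof}
Suppose first that $L={}^2B_2(q^2)$ or ${}^2G_2(q^2)$. Then $\varphi$ is an integral combination of boundedly many ordinary irreducible characters, with bounded coefficients. For odd $\ell$ this holds because the Sylow $\ell$-subgroups are cyclic and the Brauer trees have at most $6$ edges. For $\ell=2$, the decomposition matrix of the principal block of ${}^2G_2(q^2)$ is given in \cite{LM}, and the other blocks have defect groups of order at most $4$. So $|\varphi(u)|=O(|C_L(u)|^{1/2})$, which is $O(q^2)$, respectively $O(q^3)$. By \cite{LaS}, $n$ is at least a constant times $q^3$, respectively $q^4$.

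Now let $L$ be any other group, and let $U$ be a Sylow $p$-subgroup containing $u$. By \cite[Theorem 3.3.1]{GLS}, $Z(U)$ is either the centre $X$ of a root subgroup, or a product of two root subgroups of different lengths. In the latter case let $X$ be either factor. We claim that $\dim V^X=o(n)$.

Let $X'$ be the corresponding subgroup of an opposite Borel subgroup. Then $H=\langle X,X'\rangle$ is quasi-simple of type $A_1$ or ${}^2B_2$. Every non-trivial irreducible $\F H$-module $S$ satisfies
$$\dim S^X+\dim H^1(H,S)=o(\dim S).$$
Indeed, $\dim H^1(H,S)$ is bounded \cite{GTi}; in type $A_1$ we have $\dim S^X\leq2$; and in type ${}^2B_2$ the previous paragraph applies. As $H$ is perfect, the long exact cohomology sequence shows that $\dim V^H$ is at least the number of trivial $H$-composition factors of $V$, minus the sum of $\dim H^1(H,S)$ over the other factors. Therefore $V^X\cap V^{X'}$ has codimension $o(n)$ in $V^X$.

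For large $q$, any two Borel subgroups have a common opposite. So $V^X\cap V^{X^g}$ has codimension $o(n)$ in $V^X$ for every $g\in L$. Boundedly many conjugates of $X$ generate $\tL$ by \cite{GS}, and $V^{\tL}=0$. This proves the claim.

Suppose that $u\in Z(U)$, and let $Z$ be the product of those factors $X$ in which $u$ has a non-trivial component. Under a Cartan subgroup, the orbit of $u$ makes up a proportion of $Z$ which is bounded below, and the orbit lengths of the non-trivial characters of $Z$ tend to infinity. Together with the claim, this shows that every weight space $V_\chi$ of $Z$ has dimension $o(n)$. Hence
$$|Z|^{-1}\sum_{z\in Z}|\varphi(z)|^2=\sum_\chi(\dim V_\chi)^2=o(n^2),$$
and so $\varphi(u)=o(n)$.

If $u\notin Z(U)$, then Lemma \ref{coprime}(1) gives
$$|\varphi(u)/n|^2\leq|U:C_U(u)|^{-1}+\max\{|\varphi([y,u])|/n: y\in U,\ [y,u]\neq1\}.$$
The lemma follows from Lemma \ref{index}, by induction along the upper central series of $U$, which has bounded length.
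\end{proof}

\begin{lemma}\label{parab}
If $\bar x$ normalises a proper $\sigma$-stable parabolic subgroup, then \eqref{goal} holds. If moreover $x$ is an $\ell'$-element and $\bar x\neq1$, then $\varphi(x)=o(n)$.
\end{lemma}

\begin{proof}
Let $Q$ be the group of $\sigma$-fixed points of the unipotent radical, and let $k\geq1$ be least with $\bar x^k\in Z(Q)$. Then $x^k$ is a scalar multiple of an element of $Z(Q)$. So $\kappa(x^k)\leq1/|\bar x^k|+o(1)$ by Lemma \ref{unip}, which also settles the case $k=1$. For $0<j<k$, Lemmas \ref{index} and \ref{unip} give $\tau(x^j)\leq|Q:C_Q(\bar x^j)|^{-1}+o(1)=o(1)$. Now apply Lemma \ref{coprime}.
\end{proof}

\subsection{Maximal tori}

Let $\bT$ be a $\sigma$-stable maximal torus, and put $T=\bT^\sigma$. We call $\bT$ \emph{good} if every $x$ with $1\neq\bar x\in T$ satisfies:
\begin{itemize}
\item[(A)] if $x$ is an $\ell'$-element, then $\varphi(x)=o(n)$;
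\item[(B)] if $|x|=\ell$, then $\kappa(x)\leq1/\ell+o(1)$.
\end{itemize}
The pre-image $\tilde T$ of $T\cap L$ in $\tL$ is the image of a torus of $\bG_{\rm sc}^\sigma$. So it is abelian, and it is centralised by every $x$ with $\bar x\in T$.

\begin{lemma}\label{norm}
If $\bT$ is good and $\bar x$ normalises $\bT$, then \eqref{goal} holds.
\end{lemma}

\begin{proof}
Suppose first that $\bar x\in T$. Let $x'$ and $x''$ be the $\ell'$-part and the $\ell$-part of $x$. By (A), every eigenspace of $x'$ has dimension at most $n/|\bar x'|+o(n)$. So we may assume that $x''$ has a power $y$ of order $\ell$. If $\ell\to\infty$, then $\kappa(x)\leq\kappa(y)=o(1)$ by (B). If $\ell$ is bounded, then (B) shows that $y$ has $o(n)$ Jordan blocks of size less than $\ell$. Hence $x''$ has $o(n)$ Jordan blocks of size less than $|x''|$, and \eqref{goal} follows.

In general let $k\geq1$ be least with $\bar x^k\in T$. We may assume that $k$ is constant or tends to infinity. Put $J=k$ in the first case, and let $J$ be any fixed integer in the second. For $0<j<J$, the endomorphism $u\mapsto u^{-1}x^jux^{-j}$ of $T\cap L$ has image of order tending to infinity, by Lemma \ref{index}. As $T$ has bounded rank, we can choose $u\in\tilde T$ such that the orders of all $J-1$ images tend to infinity. By the previous paragraph, $\dim\ker(u-x^jux^{-j})=o(n)$. Lemma \ref{vdm} now gives $\kappa(x)\leq\kappa(x^k)/k+o(1)$ in the first case, and $\kappa(x)=o(1)$ in the second.
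\end{proof}

By Lemmas \ref{dich}, \ref{parab} and \ref{norm}, the next proposition completes the proof of Theorem \ref{eigen}(1).

\begin{propo}\label{good}
Every $\sigma$-stable maximal torus is good.
\end{propo}

\begin{proof}
We use induction on $\dim\bG$. Note that (A) and (B), once known for irreducible modules, extend to all modules without trivial composition factors. Indeed, on a composition factor of $\langle\tL,x\rangle$ which is reducible for $\tL$, we have $\varphi(x)=0$ in case (A) and $\kappa(x)=1/\ell$ in case (B).

If $\bar x$ is not regular, it centralises a non-trivial $p$-element, and Lemma \ref{parab} applies. So assume that $C_\bG(\bar x)^\circ=\bT$.

\smallskip\noindent
(I) Suppose that $\bT<\mathbf H<\bG$ for some $\sigma$-stable connected reductive group $\mathbf H$. A $\sigma$-orbit of simple factors of $\mathbf H$ yields a quasi-simple subgroup $\tilde H$ of $\tL$, of Lie type in characteristic $p$. As $\bar x$ is regular, $x$ induces on $\tilde H$ a non-trivial semisimple inner-diagonal automorphism. By Lemma \ref{unip}, a Sylow $p$-subgroup of $\tilde H$ has a fixed space of dimension $o(n)$. So the composition factors of $\langle\tilde H,x\rangle$ on which $\tilde H$ is trivial have total dimension $o(n)$. Induction applies to the others, and (A) and (B) follow.

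From now on assume that there is no such $\mathbf H$. Then every non-trivial element of $T$ is regular, and the root system $\Phi$ of $\bT$ has no $\sigma$-stable closed subsystem other than $\emptyset$ and $\Phi$. The same holds for the dual system $\Phi^\vee$. This is clear if $\Phi$ is simply laced. Otherwise $\sigma$ cannot preserve the set of long roots, so it is of Suzuki--Ree type. It then identifies $\Phi$ with $\Phi^\vee$, and a $\sigma$-stable set of roots is closed exactly when its set of coroots is closed.

\smallskip\noindent
(II) We prove (A). Take a regular embedding of $\bG_{\rm sc}$ in a group $\hat\bG$ with connected centre, and let $\hat\bT$ be the pre-image of $\bT$. Write $\hat G$, $\hat T$ and $\hat N$ for the $\sigma$-fixed points of $\hat\bG$, $\hat\bT$ and $N_{\hat\bG}(\hat\bT)$. Lift $\bar x$ to an $\ell'$-element $\hat x\in\hat T$.

The module $V$ extends to the normal subgroup $\langle\bG_{\rm sc}^\sigma,\hat x\rangle$ of $\hat G$, with $\hat x$ acting as a multiple of $x$. As $\hat G=\bG_{\rm sc}^\sigma\hat T$, an irreducible $\hat G$-module lying over this extension restricts to a sum of its $\hat T$-conjugates. All of these have the same Brauer character value at $\hat x$. So we may assume that $V$ is an irreducible $\hat G$-module.

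Let $\psi$ be a combination of ordinary characters in the block of $V$ which agrees with $\varphi$ on $\ell'$-elements. Let $f=\sum_\theta\langle\psi,R_{\hat\bT}(\theta)\rangle\,\theta$ be its Deligne--Lusztig restriction to $\hat T$. The character formula \cite[Proposition 12.2]{DM} gives
$$f(\hat x)=\varphi(\hat x)\qquad\text{and}\qquad f(1)=\frac{|\hat T|}{|\hat G|}\sum_{u\text{ unipotent}}Q(u)\varphi(u),$$
where $Q$ is the Green function of $\hat\bT$.

By the theorem of Brou\'e and Michel \cite{BM} (see also \cite{BR}), the $\ell'$-parts of all the $\theta$ occurring in $f$ are geometrically conjugate. They correspond to conjugate $\sigma$-fixed elements of the dual torus. The centralisers of these elements are connected, so by the statement on $\Phi^\vee$ each centraliser is either the dual torus or the whole dual group. In both cases the $\ell'$-parts lie in a single $\hat N$-orbit. As $f$ is $\hat N$-invariant, its restriction to the $\ell'$-part of $\hat T$ is a multiple of one orbit sum of linear characters. Therefore $|\varphi(\hat x)|\leq|f(1)|$.

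There are $|\hat G|_p^2$ unipotent elements, and
$$|Q(1)|=|\hat G|_{p'}/|\hat T|,\qquad\sum_uQ(u)^2=|\hat G||\hat N|/|\hat T|^2.$$
So the Cauchy--Schwarz inequality yields
$$|f(1)|\leq\frac n{|\hat G|_p}+|\hat G|_p\Big(\frac{|\hat N|}{|\hat G|}\Big)^{1/2}\max_{u\neq1}|\varphi(u)|.$$
The coefficient of the maximum is bounded, and (A) follows from Lemma \ref{unip}.

\smallskip\noindent
(III) We prove (B). Every root is faithful on $T$, so $T$ is cyclic. Distinct conjugates of $T$ meet trivially, and the normaliser in $\bG^\sigma$ of any non-trivial subgroup of $T$ is $N=N_\bG(\bT)^\sigma$.

Suppose that $\ell\nmid|N:T|$. Then a Sylow $\ell$-subgroup $D$ of $\langle\tL,x\rangle$ containing $x$ is cyclic and meets its other conjugates trivially. Its normaliser has an abelian subgroup of bounded index, namely $\langle\tilde T,x\rangle$. We may assume that $V$ is not projective. Its restriction to the normaliser is then the sum of a projective module and the Green correspondent $Y$.

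As $V$ is irreducible, $Y$ is uniserial of some length $a$ with $a\leq e_0$ or $a\geq|D|-e_0$, where $e_0\leq|N:T|$ is the inertial index \cite[Chapter VII, \S2]{Fe}. A generator of $D$ acts on $Y$ with boundedly many Jordan blocks, all of size $a$. On each of them $x$ has $\min(a,|D|/\ell)\leq a/\ell+e_0$ Jordan blocks. Hence $\kappa(x)\leq1/\ell+O(1/n)$.

Finally, suppose that $\ell$ divides $|N:T|$. The $\ell$-elements of $N$ centralise $\bar x$, so $\ell$ divides the order of the component group of $C_\bG(\bar x)$. Hence $\ell$ divides $|Z(\bG_{\rm sc})|$. On the other hand, the order of a regular semisimple element is at least the Coxeter number. So $\bG$ has type $A_{\ell-1}$.

Thus $\bar x$ is represented in $\GL_\ell(q)$, or in $\mathrm{GU}_\ell(q)$ with $\ell>2$, by a matrix with characteristic polynomial $t^\ell-\lambda$. After conjugation this matrix is monomial, with respect to an orthonormal basis in the unitary case. So $\bar x$ normalises the diagonal torus. That torus is good, by Lemma \ref{parab} in the linear case and by (I) in the unitary case. Now (B) follows from Lemma \ref{norm}.
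\end{proof}

\section{Generating systems of some irreducible groups}\label{systems}

In this section we consider a sequence of finite groups $G\leq\PGL(V)$ with systems such that $\limsup\eps(V)\leq0$.

\subsection{Almost simple groups of Lie type}

\begin{propo}\label{nolie}
It is impossible that $L\leq G\leq\Aut L$, where $L$ is of Lie type, $|L|\to\infty$, and $V$ is a cross-characteristic representation. In particular, Theorem {\rm\ref{lie}} holds.
\end{propo}

\begin{proof}
We apply Lemma \ref{sign} with $K=1$. If the rank is bounded, put $s(x)=1$ for all $x\neq1$. Then \eqref{local} holds by Theorem \ref{eigen}(1). So $G$ is soluble or of bounded order, which is absurd.

Otherwise we may assume that $L$ is classical and $m\to\infty$. Put $s(x)=\supp(x)/m$. Then \eqref{local} holds by Proposition \ref{class} and Corollary \ref{gap}. So $G$ has a normal subgroup of bounded index generated by boundedly many elements of support $o(m)$. These have a common eigenvector on the natural module. But the subgroup contains $L$, a contradiction.
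\end{proof}

\subsection{Groups of symplectic type}

\begin{propo}\label{sympl}
Suppose that $n\to\infty$ and that $G$ has an abelian minimal normal subgroup $E$ which is irreducible on $V$. Then, along a subsequence, $G/E$ is soluble or of bounded order.
\end{propo}

\begin{proof}
We work with pre-images in $\SL(V)$. The group $E$ is an elementary abelian $p$-group with $p\neq\ell$, and commutators in its pre-image $\tilde E$ define a non-degenerate pairing on $E$. Thus $C_G(E)=E$ and $|E|=n^2$, and representatives of the elements of $E$ form a basis of $\End V$. A non-scalar $z\in\tilde E$ has $\varphi(z)=0$ and $\kappa(z)=1/p$. If $y\in G\setminus E$, then some $[y,z]$ is such an element, so $\kappa(y)\leq3/4$.

Put $K=E$ and $s(x)=\log|E:C_E(x)|/\log|E|$. We verify \eqref{local} for $x$ of type $k$. If $k=\infty$, then $x$ has $o(|E|)$ orbits on $E$. As $x$ acts monomially on $\End V$, its centraliser has dimension $o(n^2)$. So $\kappa(x)=o(1)$ by Lemma \ref{elem}(4).

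Let $k<\infty$ and $y=x^k$. Commutation with $y$ defines a homomorphism $C_E(y)\to\F^\times$. If it is non-trivial, then $\kappa(x)\leq\kappa(y)\leq1/p$. So we may assume that it is trivial or that $p$ is bounded. Then $Q=C_{\tilde E}(y)$ has index $|E|^{o(1)}$ in $\tilde E$. As $\varphi$ vanishes on the non-scalar elements of $Q$, we have $\tau(x^j)\leq|E|^{-s(x^j)+o(1)}=o(1)$ for $0<j<k$. By Lemma \ref{coprime}(2), $\kappa(x)\leq\kappa(y)/k+o(1)$, and \eqref{local} follows.

By Lemma \ref{sign}, either $G/E$ is soluble, or it has a normal subgroup of bounded index with a non-trivial fixed point on $E$. As $E$ is minimal normal and $C_G(E)=E$, such a subgroup is trivial.
\end{proof}

\subsection{Tensor-induced groups}

\begin{propo}\label{tensor}
Suppose that $G$ has a minimal normal subgroup $L^t$, with $L$ non-abelian simple, which is irreducible on $V$. Let $P\leq S_t$ be the group induced by $G$ on the simple factors.
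\begin{itemize}
\item[(1)] Along a subsequence, $P$ is soluble or of bounded order.
\item[(2)] It is impossible that $L$ is of Lie type in characteristic other than $\ell$ and $|L|\to\infty$.
\end{itemize}
\end{propo}

\begin{proof}
We have $V=W_1\otimes\dots\otimes W_t$, where $G$ permutes the factors and $\dim W_i=w\geq2$. Let $x\in G$, let $I$ be an $x$-stable set of indices, and write $V=V_I\otimes V'$ accordingly. Choose full flags in the $W_i$, $i\in I$, which are permuted by $x$, and filter $V_I$ by total degree. The graded space is a sum of lines indexed by the words $\omega\in\{1,\dots,w\}^I$, and $x$ permutes these lines by permuting coordinates. Let $a(\omega)$ be the length of the orbit of $\omega$. By Lemma \ref{elem}(2) and (3),
\begin{equation}\label{words}
\kappa(x)\leq w^{-|I|}\sum_\omega\frac{\kappa_{V'}(x^{a(\omega)})}{a(\omega)}.
\end{equation}
A permutation which moves $b$ coordinates fixes a proportion at most $w^{-b/2}$ of the words. In particular, taking $V_I=V$, we get $\kappa(x)\leq3/4$ if $x$ moves some factor.

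Suppose that $t\to\infty$, and let $s(x)$ be the proportion of factors moved by $x$. To prove (1), let $K$ be the kernel of $G\to P$. To prove (2), assume the contrary and let $K=1$. If $x$ has type $k$, then \eqref{words} with $V_I=V$ gives $\limsup\kappa(x)\leq1/k$.

Let $k<\infty$ and $y=x^k\notin K$. If $y$ moves a factor, let $V'$ correspond to the cycle of $x$ through that factor. This cycle has length $o(t)$, and $\kappa_{V'}(y)\leq3/4$. If $y$ moves no factor, then we are in case (2), and we take a cycle through a factor on which $y$ is not scalar. This cycle has length at most $k$, and $\kappa_{V'}(y)$ is bounded away from $1$ by Theorem \ref{eigen}(1) and Corollary \ref{gap}. In both cases all but a proportion $o(1)$ of the words in the remaining indices have $a(\omega)\geq k$. So \eqref{words} gives $\limsup\kappa(x)<1/k$.

Thus Lemma \ref{sign} applies. A normal subgroup generated by boundedly many elements of length $o(1)$ fixes some factor, and hence all factors. Its index is then at least $t$. So $G/K$ is soluble, which proves (1) and (2) when $t\to\infty$.

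Now let $t$ be constant. Then (1) is trivial. Assume that (2) fails, so that $w\to\infty$. We claim that every cycle $c$ of $x\in G$ satisfies
\begin{equation}\label{cycle}
\kappa_V(x)\leq\kappa_{W_1}(x_c)/|c|+o(1),
\end{equation}
with no error term if $|c|=1$. By Lemma \ref{elem}(2), we may assume that $c$ is the only cycle, of length $a>1$.

Put $B=\lceil\sqrt w\,\rceil$. Cutting the Jordan blocks of $x_c$ into pieces gives a filtration of $W_1$ whose graded operator $y$ has Jordan blocks of size at most $B$ and satisfies $\kappa(y)\leq\kappa(x_c)+1/B$. Transport this filtration to the other factors by $x$. The graded space of $V$ is a sum of tensor products of blocks, which $x$ permutes. The products of $a$ distinct blocks lie in orbits of length $a$, and the others account for a proportion at most $a^2B/w$ of the dimension. So $\kappa_V(x)\leq\kappa(y^{\otimes a})/a+a^2B/w$, and \eqref{cycle} follows.

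Only boundedly many $x_i$ move a factor, since each such $x_i$ has $\kappa(x_i)\leq3/4$. Apply \eqref{RH} to the stabiliser of the first factor. By \eqref{cycle}, $\eps(W_1)\leq t\eps(V)+o(1)$. The stabiliser induces on $W_1$ an almost simple group with socle $L$, and this contradicts Proposition \ref{nolie}.
\end{proof}

\section{Proof of the Main Theorem}\label{final}

We first prove the stronger statement for primitive groups.

\begin{theo}\label{prim}
There are absolute constants $c>0$ and $N$ with the following property. Let $G\leq\PGL(V)$ be a finite primitive irreducible group having a system with $\eps(V)\leq c$. Then every composition factor of $G$ is cyclic, alternating, of Lie type in characteristic $\ell$, or of order at most $N$.
\end{theo}

\begin{proof}
Otherwise there is a sequence of such groups with $\limsup\eps(V)\leq0$, having composition factors $L_0$ of Lie type in characteristic other than $\ell$ with $|L_0|\to\infty$.

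Suppose that $V=V_1\otimes V_2$ as a projective representation. Then each $V_i$ is primitive and irreducible, and $\eps(V_i)\leq\eps(V)$ by Lemma \ref{elem}(2). As $G$ is a subdirect product of its images in the groups $\PGL(V_i)$, one of these images has $L_0$ as a composition factor. So we may assume that $V$ is tensor-indecomposable. By Clifford's theorem, a minimal normal subgroup $E$ of $G$ is then irreducible.

By the theorem of Larsen and Pink \cite[Theorem 0.2]{LaP}, a non-abelian composition factor of a finite subgroup of $\GL_n(\F)$ is of Lie type in characteristic $\ell$ or has order bounded in terms of $n$. Hence $n\to\infty$, and Proposition \ref{sympl} shows that $E$ is eventually non-abelian. So $E=L^t$ and $G\leq\Aut(L)\wr S_t$. As $\mathrm{Out}(L)$ is soluble, $L_0$ is either $L$ or a composition factor of the group $P$ of Proposition \ref{tensor}. That proposition excludes both possibilities.
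\end{proof}

\begin{proof}[Proof of the Main Theorem]
Write $V=W_1\oplus\dots\oplus W_t$, where $G$ permutes the summands and $w=\dim W_1$ is as small as possible. The stabiliser $H$ of $W=W_1$ is primitive and irreducible on $W$. By Lemma \ref{elem}(3), the cycles $c$ of each $x_i$ on the summands satisfy $\sum_c\kappa_W(x_c)\geq t\kappa_V(x_i)$. So \eqref{RH} gives
$$\eps(W)\leq t\,\eps(V)\leq e/w.$$

In particular, the covering of the sphere defined by $H$ has genus at most $1+e/2$. By the theorem of Frohardt and Magaard \cite{FM}, the composition factors of the permutation group induced by $G$ on the summands are cyclic, alternating, or of order bounded in terms of $e$.

The kernel of this permutation action is a subdirect product of its images in the groups $\GL(W_i)$. Each of these is isomorphic to a normal subgroup of the image of $H$ in $\GL(W)$. It therefore remains to consider the composition factors of that image. If $w\geq e/c$, apply Theorem \ref{prim}. If $w<e/c$, apply the theorem of Larsen and Pink.
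\end{proof}

\begin{proof}[Proof of Corollary \ref{rigid}]
We use the standard dimension count. Let $\mathcal C_i$ be the conjugacy class of $x_i$ in $\GL(V)$. By rigidity, the fibre over $1$ of the product map $\prod\mathcal C_i\to\SL(V)$ is a single orbit of $\PGL(V)$. Hence $\sum\dim\mathcal C_i\leq2(n^2-1)$. By Lemma \ref{elem}(4), $\dim\mathcal C_i\geq n\nu(x_i)$. So $\sum\nu(x_i)<2n$, and the Main Theorem applies with $e=0$.
\end{proof}

\begin{thebibliography}{BLST}

\bibitem[BH]{BH} F. Beukers and G. Heckman, Monodromy for the hypergeometric function ${}_nF_{n-1}$, \emph{Invent. Math.} 95 (1989), 325--354.

\bibitem[BLST]{BLST} R. Bezrukavnikov, M. W. Liebeck, A. Shalev and P. H. Tiep, Character bounds for finite groups of Lie type, \emph{Acta Math.} 221 (2018), 1--57.

\bibitem[BR]{BR} C. Bonnaf\'e and R. Rouquier, Cat\'egories d\'eriv\'ees et vari\'et\'es de Deligne--Lusztig, \emph{Publ. Math. IH\'ES} 97 (2003), 1--59.

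\bibitem[BM]{BM} M. Brou\'e and J. Michel, Blocs et s\'eries de Lusztig dans un groupe r\'eductif fini, \emph{J. reine angew. Math.} 395 (1989), 56--67.

\bibitem[DR]{DR} M. Dettweiler and S. Reiter, An algorithm of Katz and its application to the inverse Galois problem, \emph{J. Symbolic Comput.} 30 (2000), 761--798.

\bibitem[DM]{DM} F. Digne and J. Michel, \emph{Representations of Finite Groups of Lie Type}, Cambridge Univ. Press, 1991.

\bibitem[DPZ]{DPZ} L. Di Martino, M. A. Pellegrini and A. E. Zalesski, Almost cyclic elements in cross-characteristic representations of finite groups of Lie type, arXiv:1806.07885.

\bibitem[Fe]{Fe} W. Feit, \emph{The Representation Theory of Finite Groups}, North-Holland, 1982.

\bibitem[FM]{FM} D. Frohardt and K. Magaard, Composition factors of monodromy groups, \emph{Ann. of Math.} 154 (2001), 327--345.

\bibitem[Gl]{Gl} D. Gluck, Sharper character value estimates for groups of Lie type, \emph{J. Algebra} 174 (1995), 229--266.

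\bibitem[GLS]{GLS} D. Gorenstein, R. Lyons and R. Solomon, \emph{The Classification of the Finite Simple Groups, Number 3}, Amer. Math. Soc., 1998.

\bibitem[GS]{GS} R. M. Guralnick and J. Saxl, Generation of finite almost simple groups by conjugates, \emph{J. Algebra} 268 (2003), 519--571.

\bibitem[GT]{GT} R. M. Guralnick and J. G. Thompson, Finite groups of genus zero, \emph{J. Algebra} 131 (1990), 303--341.

\bibitem[GTi]{GTi} R. M. Guralnick and P. H. Tiep, First cohomology groups of Chevalley groups in cross characteristic, \emph{Ann. of Math.} 174 (2011), 543--559.

\bibitem[Ka]{Ka} N. M. Katz, \emph{Rigid Local Systems}, Ann. of Math. Studies 139, Princeton Univ. Press, 1996.

\bibitem[LaS]{LaS} V. Landazuri and G. M. Seitz, On the minimal degrees of projective representations of the finite Chevalley groups, \emph{J. Algebra} 32 (1974), 418--443.

\bibitem[LM]{LM} P. Landrock and G. O. Michler, Principal $2$-blocks of the simple groups of Ree type, \emph{Trans. Amer. Math. Soc.} 260 (1980), 83--111.

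\bibitem[LaP]{LaP} M. Larsen and R. Pink, Finite subgroups of algebraic groups, \emph{J. Amer. Math. Soc.} 24 (2011), 1105--1158.

\bibitem[LST]{LST} M. Larsen, A. Shalev and P. H. Tiep, The Waring problem for finite simple groups, \emph{Ann. of Math.} 174 (2011), 1885--1950.

\bibitem[LT]{LT} M. Larsen and P. H. Tiep, Uniform character bounds for finite classical groups, \emph{Ann. of Math.} 200 (2024), 1--70.

\bibitem[LN]{LN} R. Lidl and H. Niederreiter, \emph{Finite Fields}, 2nd ed., Cambridge Univ. Press, 1997.

\bibitem[LiP]{LiP} M. W. Liebeck and L. Pyber, Upper bounds for the number of conjugacy classes of a finite group, \emph{J. Algebra} 198 (1997), 538--562.

\bibitem[LiS]{LiS} M. W. Liebeck and A. Shalev, Diameters of finite simple groups: sharp bounds and applications, \emph{Ann. of Math.} 154 (2001), 383--406.

\bibitem[NZ]{NZ} D. Neftin and M. E. Zieve, Monodromy groups of indecomposable coverings of bounded genus, arXiv:2403.17167.

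\bibitem[Sc]{Sc} L. L. Scott, Matrices and cohomology, \emph{Ann. of Math.} 105 (1977), 473--492.

\bibitem[St]{St} R. Steinberg, Endomorphisms of linear algebraic groups, \emph{Mem. Amer. Math. Soc.} 80 (1968).

\bibitem[SV]{SV} K. Strambach and H. V\"olklein, On linearly rigid tuples, \emph{J. reine angew. Math.} 510 (1999), 57--62.

\bibitem[TZ]{TZ} P. H. Tiep and A. E. Zalesskii, Hall--Higman type theorems for semisimple elements of finite classical groups, arXiv:0810.0855.

\bibitem[Vo]{Vo} H. V\"olklein, Rigid generators of classical groups, \emph{Math. Ann.} 311 (1998), 421--438.

\bibitem[Za]{Za} A. E. Zalesski, Linear groups of alternating type containing non-scalar elements with all but one eigenvalues of multiplicity 1, arXiv:2509.05770.

\end{thebibliography}

\end{document}
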